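# A spinorial refinement of the Hawking mass and lower bounds for the Bartnik mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a closed mean convex surface $\Sigma$ in a Riemannian $3$-manifold we attach a number $m_D(\Sigma)$, computed from its area and one eigenvalue of its Dirac operator. If the scalar curvature is non-negative (resp. at least $-6$) and $\Sigma$ bounds a compact domain, then $m_D(\Sigma)\ge0$, with strict inequality unless the domain is flat (resp. hyperbolic). On spheres in the first setting, $m_D$ dominates the Hawking mass. We prove that, for outer-minimising $\Sigma$, the weak inverse mean curvature flow does not lower $m_D$, and that $m_D(\Sigma)$ is at most the total mass. This holds in asymptotically flat manifolds and also in asymptotically hyperbolic ones, where the corresponding statement for the Hawking mass is false. We infer a sharp, explicit and strictly positive lower bound on the Bartnik mass of every mean convex domain which is not locally isometric to the model space. We also show that the hyperbolic Bartnik mass converges to the total mass along exhaustions, and that the hyperbolic mass bounds the Hawking mass of outer-minimising constant mean curvature spheres.

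## 1. Introduction

This paper extends the Huisken–Ilmanen inequality between total mass and Hawking mass in two directions. We replace the Hawking mass by a quantity which is never negative on the boundary of a domain, and we allow a negative cosmological constant.

### 1.1 Some background and motivation

All $3$-manifolds are connected and oriented, and carry a spin structure. We fix $\kappa\in\{0,1\}$ and consider complete one-ended manifolds $(M,g)$ with compact boundary and $\mathrm{Sc}\ge-6\kappa^2$.

If $\kappa=0$, we assume that $(M,g)$ is *asymptotically flat* (AF): $g-\delta=O_2(|x|^{-q})$ for some $q>1/2$, and $\mathrm{Sc}$ is integrable. Then $m(M,g)$ denotes the ADM mass [Ba1].

If $\kappa=1$, we assume that $(M,g)$ is *asymptotically hyperbolic* (AH). Writing $g_{\mathbb H}=ds^2+\sinh^2\!s\,g_{\mathbb S^2}$, this means that $g-g_{\mathbb H}$ and its first two covariant derivatives are $O(e^{-qs})$ for some $q>3/2$, and that $e^s(\mathrm{Sc}+6)$ is integrable. Each chart then has an energy-momentum vector $(\mathsf E,\mathsf P)$ [Wa, CH], normalised so that $\mathsf E$ is the mass parameter in the standard chart of Schwarzschild–anti-de Sitter space. We let $m(M,g)$ be the infimum of $\mathsf E$ over all charts. It equals $\sqrt{\mathsf E^2-|\mathsf P|^2}$ when $\mathsf E\ge|\mathsf P|$.

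#### The Hawking mass

The (generalised) Hawking mass of a closed surface is
$$m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac1{16\pi}\int_\Sigma(H^2-4\kappa^2)\Big).$$
For $\kappa=0$, Huisken and Ilmanen [HI] proved that $m\ge m_H(\Sigma)$ for connected outer-minimising surfaces in an exterior region. Their inequality has two limitations.

- The Hawking mass is negative on every non-round surface in $\mathbb R^3$. In weak fields it therefore gives information only about nearly round surfaces.
- The inequality fails for $\kappa=1$. Neves [N] showed that the limit of $m_H$ along the inverse mean curvature flow can exceed the mass.

#### The Bartnik mass

Let $\Omega$ be a compact domain with smooth boundary and $\mathrm{Sc}\ge-6\kappa^2$. Consider the manifolds $\tilde M$ as above, with minimal or empty boundary, which contain $\Omega$ isometrically in their interior. We require $\partial\Omega$ to be *outer-minimising*, that is, $|\partial\Omega|\le|\partial\Omega'\setminus\partial\tilde M|$ for all bounded domains $\Omega'\supset\Omega$. The Bartnik mass $m_B(\Omega)$ is the infimum of $m(\tilde M)$ over this class [Ba2, Br].

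Upper bounds for $m_B$ come from constructing extensions; see for instance [CCM, MWX, Wy], and [AH] for the stability of static extensions. Lower bounds must control all extensions at once.

Mondino and Templeton-Browne [MT] obtained an infinitesimal lower bound for $\kappa=0$, by evaluating $m_H$ on small perturbed geodesic spheres. They point out that Neves' example blocks this argument for $\kappa=1$. For the same reason they do not expect their sup-Hawking mass to be bounded by, or to converge to, the hyperbolic mass.

### 1.2 Statement of the main results

Let $\Sigma$ be a closed surface with unit normal $\nu$ and mean curvature $H\ge0$. It may be disconnected and of any genus. Let $D$ be the Dirac operator of its induced metric and spin structure, and let $\mathcal S_\pm$ be the half-spinor bundles.

**Definition 1.1.** Let $\mu(\Sigma)\in[0,\infty]$ be the infimum of the numbers $\mu>0$ such that
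$$\int_\Sigma\Big(\frac H2-\kappa\Big)|\chi|^2\le\mu\int_\Sigma\frac{|D\chi|^2}{H/2+\kappa}\qquad\text{for all }\chi\in H^1(\Sigma;\mathcal S_+),$$
where $0/0=0$. The *Dirac mass* of $\Sigma$ is
$$m_D(\Sigma):=\sqrt{\frac{|\Sigma|}{16\pi}}\,\big(1-\mu(\Sigma)\big).$$

If $\kappa=0$ and $H>0$, conformal covariance shows that $\mu(\Sigma)^{-1/2}$ is the smallest absolute value of a Dirac eigenvalue of the metric $\frac14H^2g|_\Sigma$. On a symmetric sphere in Schwarzschild space, $m_D$ equals the mass. The same is true in Schwarzschild–anti-de Sitter space when $H\ge2$.

The following properties are essentially reformulations of eigenvalue estimates of Hijazi–Montiel [HM], Hijazi–Montiel–Raulot [HMR1] and Bär [Bä].

**Proposition 1.2.**

1. If $\Sigma=\partial\Omega$, with $\Omega$ compact and $\mathrm{Sc}\ge-6\kappa^2$, then $m_D(\Sigma)\ge0$. Equality forces $\Omega$ to have constant curvature $-\kappa^2$. Equality holds for all mean convex domains in $\mathbb R^3$ (resp. $\mathbb H^3$), with the induced spin structure.
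2. If $\kappa=0$ and $\Sigma$ is a sphere, then $m_D(\Sigma)\ge m_H(\Sigma)$.
3. If $\kappa=1$ and $\Sigma$ is a sphere with $H\le H_0$ for a constant $H_0\ge2$, then $\mu(\Sigma)\le(H_0^2-4)|\Sigma|/16\pi$.

Our main result is that the total mass controls $m_D$. The normal of $\partial M$ always points towards infinity.

**Theorem 1.3 (Mass inequality).** *Let $(M,g)$ be AF (resp. AH), with $\mathrm{Sc}\ge-6\kappa^2$ and with non-empty boundary $\Sigma$ satisfying $H\ge0$. Let $A$ be the infimum of the areas of the surfaces enclosing $\Sigma$. If $\mu(\Sigma)<1$, then*
$$m(M,g)\ge\sqrt{\frac A{16\pi}}\,\big(1-\mu(\Sigma)\big).$$
*In particular, $m(M,g)\ge m_D(\Sigma)$ if $\Sigma$ is outer-minimising.*

It rests on the following analogue of Geroch monotonicity, which needs no topological assumption.

**Theorem 1.4 (Monotonicity).** *Under the same assumptions, let $\Sigma_t$ be the weak inverse mean curvature flow starting from $\Sigma$. Then, for a.e. $t>0$,*
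$$m_D(\Sigma_t)\ge\sqrt{A/16\pi}\,\big(1-\mu(\Sigma)\big).$$

In the next statement, $m_D(\partial\Omega)$ is the least value over the finitely many spin structures of $\Omega$. No choice is involved when $\partial\Omega$ is a sphere.

**Theorem 1.5 (Lower bound on the Bartnik mass).** *Let $\kappa\in\{0,1\}$, and let $\Omega$ be a compact domain with $\mathrm{Sc}\ge-6\kappa^2$ and $H\ge0$ on $\partial\Omega$. Then*
$$m_B(\Omega)\ge m_D(\partial\Omega)\ge0.$$
*The second inequality is strict unless $\Omega$ has constant curvature $-\kappa^2$.*

The last two results concern the hyperbolic case, and their statements do not involve spinors.

**Theorem 1.6 (Hawking mass in AH manifolds).** *Let $(M,g)$ be AH with $\mathrm{Sc}\ge-6$. Assume that $\Sigma=\partial M$ is an outer-minimising sphere with $H\le H_0$, for a constant $H_0$. Then*
$$m(M,g)\ge\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac{(H_0^2-4)|\Sigma|}{16\pi}\Big),$$
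*provided the right-hand side is positive. If $H\equiv H_0$, the right-hand side is $m_H(\Sigma)$.*

**Theorem 1.7 (Exhaustion property).** *Let $(M,g)$ be AH without boundary and with $\mathrm{Sc}\ge-6$. Assume that, in a chart with $\mathsf P=0$, it has Wang's asymptotics*
$$g=\frac{dr^2}{1+r^2}+r^2\big(g_{\mathbb S^2}+r^{-3}\mathsf h+O(r^{-4})\big),$$
*where the remainder may be differentiated twice by $r\partial_r$ and along $\mathbb S^2$. If $\{\Omega_i\}$ is an exhaustion of $M$ with outer-minimising boundaries, then $m_B(\Omega_i)\to m(M,g)$.*

**Remark 1.8 (Earlier work).** For minimal $\Sigma$ and $\kappa=0$, Theorem 1.3 is Bray's Penrose inequality [Br], obtained here by inverse mean curvature flow. The cases $H_0=0$ and $H_0=2$ of Theorem 1.6 are the two hyperbolic Penrose inequalities, for which we refer to the recent preprints [O1, O2]. We do not use these results. They concern trapped surfaces, whereas the bounds on $m_B$ require untrapped ones, with $H>2\kappa$.

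Spectral boundary conditions and Bär's estimate were combined by Herzlich [He] in a positive mass theorem with boundary. Jauregui [J] introduced a mass of the same algebraic shape as $m_D$, with a fill-in threshold in place of the eigenvalue.

The Schwarzschild examples show that Theorems 1.3–1.6 are sharp. We do not classify the cases of equality.

### 1.3 Some ideas of the proofs

Let $\omega=\pm1$ on $\mathcal S_\pm$. An upper bound on $\mu$ is a spectral gap for an operator $\mathcal E=D+a\omega-\frac b2H$, with constants $a\geq 0$ and $b\ge1$.

The quadratic form of $\mathcal E$ is a non-negative combination of Witten's boundary terms [Wi] for the two spinors $\psi$ and $\omega\psi$. Its derivative along a foliation is therefore computed by two Lichnerowicz formulas, which take the place of the Gauss–Bonnet theorem.

Along the inverse mean curvature flow, the lower order terms cancel if $a$ and $b$ solve suitable ODEs, except for one term of Heintze–Karcher type. That term has a sign by the spectral gap itself, tested on $\omega\psi$. Spinorial derivations of Heintze–Karcher inequalities appear in [HMR2].

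For the weak flow we do not differentiate eigenvalues. We prove an integral inequality for smooth spinors using the elliptic regularisation of [HI]. We then solve a Dirac-type equation with measurable coefficients by the continuity method.

At hyperbolic infinity the leaves need not become round. The resulting error has the right sign by Beckner's Sobolev inequality. The roles of the Heintze–Karcher and Beckner inequalities are modelled on Brendle–Hung–Wang [BHW].

## 2. Preliminaries and notation

**1)** Let $\mathcal S$ be the spinor bundle, and let $\langle\cdot,\cdot\rangle$ be the real part of its Hermitian product. We use Hermitian Clifford multiplication, so that $\sigma(X)^*=\sigma(X)$ and $\sigma(X)^2=|X|^2$. There is a parallel antilinear isometry $j$ of $\mathcal S$ which anticommutes with each $\sigma(X)$.

For a spinor $\psi$ and a function $a$, set
$$V=|\psi|^2,\quad \langle\xi,X\rangle=\langle\sigma(X)\psi,\psi\rangle,\quad\nabla^a_X=\nabla_X-\tfrac a2\sigma(X),\quad\mathcal D^a=\sum_i\sigma(e_i)\nabla^a_{e_i}.$$
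Witten's vector field is defined by
$$\langle\mathcal W^a(\psi),X\rangle=\langle\psi,\nabla^a_X\psi-\sigma(X)\mathcal D^a\psi\rangle.$$
We omit the superscript when $a=0$.

**2)** Given a unit vector $\nu$, the symbol $\top$ refers to $\nu^\perp$, and $\{e_\alpha\}$ is an orthonormal basis of $\nu^\perp$. Put
$$\omega=\sigma(\nu),\quad W=\langle\omega\psi,\psi\rangle,\quad\psi_\pm=\tfrac12(1\pm\omega)\psi,\quad B=-\omega\sum_\alpha\sigma(e_\alpha)\nabla_{e_\alpha},\quad B^a=B+a\omega.$$
Then $\langle\mathcal W^a(\psi),\nu\rangle=\langle\psi,B^a\psi\rangle$, $\;\omega\mathcal D^a=\nabla^a_\nu-B^a$ and $|B^a\psi|^2\le2|\nabla^{a,\top}\psi|^2$. The Lichnerowicz formula reads
$$\operatorname{div}\mathcal W^a(\psi)=|\nabla^{a,\top}\psi|^2-|B^a\psi|^2+2\langle\nabla^a_\nu\psi,B^a\psi\rangle+\tfrac14(\mathrm{Sc}+6a^2)V+\langle\nabla a,\xi\rangle.\tag{2.1}$$
No derivative of $\nu$ occurs here. For $a=0$, (2.1) holds in every dimension.

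**3)** If $\nu$ is the normal of a hypersurface, then
$$B(\omega\psi)=-\omega(B\psi+H\psi).\tag{2.2}$$
Call a closed surface *regular* if it is of class $W^{2,\ell}$ for all $\ell<\infty$ and has bounded mean curvature $H\ge0$. On such a surface $D=B+H/2$. This operator is self-adjoint with domain $H^1$, anticommutes with $\omega$ and commutes with $j$. Its quadratic form is continuous on $H^{1/2}$.

Let $h\ge0$ and $h'$ be bounded functions, and put $T\psi=D\psi-h'\psi_+-h\psi_-$. If $\psi_+\in H^1$, completing the square gives
$$\int\Big(\frac{|D\psi_+|^2}h-h'|\psi_+|^2\Big)=\int\langle\psi,T\psi\rangle+\int\frac{|(T\psi)_-|^2}h.\tag{2.3}$$

**4)** Let $\Sigma=\partial M$. We use the following facts from [HI, §§1–3, 5]; they apply because AF and AH ends carry proper subsolutions.

The weak inverse mean curvature flow is a proper, locally Lipschitz function $u\ge0$ with $u|_\Sigma=0$. For a.e. $t>0$, the set $\Omega_t=\{u<t\}$ has boundary $\Sigma\sqcup\Sigma_t$, where $\Sigma_t$ is $C^{1,\alpha}$, has area $e^tA$, and has mean curvature $H=|\nabla u|$. By elliptic regularity $\Sigma_t$ is regular.

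On compact sets, $u$ is the uniform limit of smooth, uniformly Lipschitz functions $u_\varepsilon$, along a sequence $\varepsilon\downarrow0$. They vanish on $\Sigma$, and $U=u_\varepsilon-\varepsilon z$ solves
$$\operatorname{div}\frac{\nabla U}{|\nabla U|}=|\nabla U|\quad\text{on }M\times\mathbb R.$$
It is shown in [HI, §5] that the integrals of $H^2$ over the level sets of $U$, localised in $z$, converge for a.e. $t$. By the coarea formula the $L^3$ norms of the gradients converge. Hence we may assume that $\nabla u_\varepsilon\to\nabla u$ a.e.

On $M$ we write $H=|\nabla u|$ and $\nu=\nabla u/H$. Where $H=0$, we let $\nu$ be any measurable unit field. In integrals and operators on $\Sigma$, we always use the normal $n$ and the mean curvature $H_\Sigma$ of $\Sigma$ itself.

### 2.1 The spectral gap

For $p\ge0$ and $\mu>0$, we say that a regular surface satisfies $G(p,\mu)$ if
$$\int\Big(\frac H2-p\Big)|\chi|^2\le\mu\int\frac{|D\chi|^2}{H/2+p}\qquad\text{for all }\chi\in H^1(\mathcal S_+).$$
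It does so *strictly* if the inequality is strict for all $\chi\ne0$.

**Lemma 2.1.** *Let $p>0$, $b=\mu^{-1/2}$, $a=bp$ and $\varrho=bH/2$. Then $\|(D+a\omega)^{-1}\|_{L^2\to L^2}\le1/a$. If $G(p,\mu)$ holds, then*
$$\|\sqrt\varrho\,(D+a\omega)^{-1}\sqrt\varrho\,\|\le1.$$
*If it holds strictly, then $D+a\omega-c\varrho$ is invertible for every $c\in[0,1]$.*

*Proof.* The first claim follows from $(D+a\omega)^2=D^2+a^2$.

Suppose that $(D+a\omega)\psi=c\varrho\psi$ with $c\in[0,1]$. Then $D\psi_+=(c\varrho+a)\psi_-$ and $D\psi_-=(c\varrho-a)\psi_+$, so $G(p,\mu)$ gives
$$\int(\varrho-a)|\psi_+|^2\le\int\frac{|D\psi_+|^2}{\varrho+a}\le\int\frac{|D\psi_+|^2}{c\varrho+a}=\int(c\varrho-a)|\psi_+|^2.$$
Thus equality holds throughout. In the strict case this forces $\psi_+=0$, and hence $\psi=0$. In the non-strict case with $c<1$ it forces $\varrho\psi=0$, and again $\psi=0$.

So the compact self-adjoint operator in the statement has no eigenvalue above $1$. Its spectrum is symmetric, because $j\omega$ anticommutes with $D+a\omega$. ∎

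## 3. Monotonicity along the weak inverse mean curvature flow

This section is devoted to the following result.

**Proposition 3.1.** *Let $k>0$ satisfy $\mathrm{Sc}>-6k^2$, and assume $H_\Sigma\ge0$. Let $p_0\in(0,k]$ and $\mu_0\in(0,1)$ satisfy $k^2\mu_0\le p_0^2$. Suppose that $\Sigma$ satisfies $G(p,\mu_0)$ strictly for every $p\in[p_0,k]$. For $\lambda\in[0,1]$ put*
$$\mu_\lambda(t)=1-\lambda(1-\mu_0)e^{-t/2},\qquad p_\lambda(t)^2=k^2-\lambda(k^2-p_0^2)e^{-3t/2}.$$
*Then $\Sigma_t$ satisfies $G(p_1(t),\mu_1(t))$ for a.e. $t>0$.*

Fix $t_*>0$. We say that *the gap holds at $\lambda$* if $\Sigma_t$ satisfies $G(p_\lambda(t),\mu_\lambda(t))$ for a.e. $t<t_*$.

Set $b=\mu_\lambda^{-1/2}$, $a=bp_\lambda$ and $\beta=(b-1)/2$. For $t\ge0$ we have $b\ge1$, $a\ge k$ and
$$\dot b=-\frac{b(b^2-1)}4,\qquad\dot a=\frac{a(b^2-1)}2-\frac{3b^2(a^2-k^2)}{4a}.\tag{3.1}$$
We regard $a,b,\beta$ as functions on $M$ by composing with $u$, and define
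$$\mathcal E=B^a-\beta H.$$
On a leaf, $\mathcal E=D+a\omega-\frac b2H$.

For small $\eta>0$ let
$$w=H^\eta,\qquad\varphi=\frac{H^{1+\eta}+\eta}{1+\eta},\qquad\mathrm{Err}=\eta V+\eta|\psi||\nabla\psi|+\eta^{-1}|\mathcal E\psi|^2.$$
Constants $C$ may depend on $t_*$ and on the data, but not on $\eta$, $\lambda$ or $\psi$. Since $H$ is locally bounded,
$$0\le\varphi-H\le C\eta,\qquad|wH-H|\le C\eta,\qquad w\le1+C\eta.\tag{3.2}$$

### 3.1 A weighted evolution inequality for the mean curvature

**Lemma 3.2.** *Let $\psi$ be smooth, and put*
$$\mathcal R=\tfrac12(\mathrm{Sc}+6a^2)V-\tfrac14(b^2+1)H^2V-abHW.$$
*For every non-negative $f\in C_c^\infty((-\infty,t_*))$,*
$$\int_M\Big(f'(u)H\varphi V+f(u)\langle\nabla V,\nabla u\rangle\Big)+f(0)\int_\Sigma(H_\Sigma+C\eta)V\ \ge\ \int_Mf(u)\,\big(w\mathcal R-C\,\mathrm{Err}\big).$$

*Proof.* We work on $M\times\mathbb R$ with the spinor bundle $\mathcal S\oplus\mathcal S$. Vectors $X\in TM$ act by $\sigma(X)\oplus(-\sigma(X))$, and $\partial_z$ exchanges the summands. We identify $\psi$ with $(\psi,0)$.

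Until the final passage to the limit, $\nu$, $H$ and all derived quantities refer to the level sets of $U=u_\varepsilon-\varepsilon z$, and $a,b,f$ are evaluated at $u_\varepsilon$. All of these are independent of $z$. We have
$$H=|\nabla U|,\qquad\langle\nu,\partial_z\rangle=-\varepsilon/H,\qquad\tau:=\nabla_\nu\nu=\nabla^\top\log H.$$
We write $o(1)$ for terms tending to zero uniformly as $\varepsilon\to0$, with $\eta,\psi,f$ fixed.

**Step 1: a divergence identity.** We claim that
$$\mathcal W(\psi)+\mathcal W(\omega\psi)+2a\,\xi^\top=-HV\nu+Y,\tag{3.3}$$
where
$$Y\perp\nu,\qquad|Y-V\tau|\le C(V+|\psi||\nabla^\top\psi|).$$
The normal component follows from (2.2). Now consider the component of $\mathcal W(\psi)+\mathcal W(\omega\psi)$ along a vector $X\perp\nu$:

- the two terms containing $\nabla_\nu\psi$ cancel;
- the term containing $\nabla_\nu\omega=\sigma(\tau)$ equals $V\langle\tau,X\rangle$;
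- the terms containing tangential derivatives of $\omega$ sum to $\langle\psi,\omega\sigma(\nabla_X\nu-HX)\psi\rangle$, which vanishes because the endomorphism is skew.

The remaining terms are bounded by $C|\psi||\nabla^\top\psi|$. This proves the claim.

Put
$$\Gamma^2=|\nabla^\top\psi|^2+|\nabla^\top(\omega\psi)|^2,\qquad F^2=|B\psi|^2+|B\psi+H\psi|^2.$$
We take the divergence of (3.3), using (2.1), (2.2), $\nabla^\top a=O(\varepsilon)$ and
$$\operatorname{div}\xi^\top=-2\langle B\psi,\omega\psi\rangle-HW-\langle\xi,\tau\rangle.$$
The terms $H\nu(V)$ and $2a\langle\xi,\tau\rangle$ cancel, and we find
$$-V\operatorname{div}(H\nu)+\operatorname{div}Y=\Gamma^2-F^2+\tfrac12\mathrm{Sc}\,V-4a\langle B\psi,\omega\psi\rangle-2aHW-2\langle\omega\sigma(\tau)\psi,\mathcal E\psi\rangle+o(1).$$
Substitute $B\psi=\mathcal E\psi-a\omega\psi+\beta H\psi$. Up to errors $O(|\psi||\mathcal E\psi|+|\mathcal E\psi|^2)$,
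$$F^2=2a^2V+\tfrac12(b^2+1)H^2V-2abHW,$$
$$-4a\langle B\psi,\omega\psi\rangle-2aHW=4a^2V-2abHW.$$
Young's inequality now gives
$$-V\operatorname{div}(H\nu)+\operatorname{div}Y\ge\Gamma^2-\tfrac12F^2+\mathcal R-\tfrac\eta4|\tau|^2V-C\eta V-C\eta^{-1}|\mathcal E\psi|^2-o(1).\tag{3.4}$$

**Step 2: inserting the weight.** Since $d\varphi/dH=w$ and $\nabla^\top w=\eta w\tau$,
$$-V\operatorname{div}(\varphi\nu)+\operatorname{div}(wY)=w\big(-V\operatorname{div}(H\nu)+\operatorname{div}Y\big)+\eta w\langle\tau,Y\rangle-(\varphi-wH)HV.$$
By the bound on $Y$, we have $\langle\tau,Y\rangle\ge\frac34|\tau|^2V-C(\Gamma^2+V)$.

Suppose first that $H\ge\sqrt\varepsilon$, and let $e_0$ be the unit vector along $\partial_z^\top$. For any $z$-independent spinor $\phi$ we have $|\nabla_{e_0}\phi|\le2\sqrt\varepsilon\,|\nabla_\nu\phi|$. Apply this to $\psi$ and $\omega\psi$, and use Cauchy–Schwarz in the other two tangential directions. This gives
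$$F^2\le2(1+\eta)\Gamma^2+C\eta^{-1}\varepsilon\,(|\nabla\psi|^2+|\tau|^2V).$$
Also $F^2\le C(V+|\mathcal E\psi|^2)$. Hence, for small $\varepsilon$, (3.2) and (3.4) yield
$$-V\operatorname{div}(\varphi\nu)+\operatorname{div}(wY)\ge w\big(\mathcal R+\tfrac\eta4|\tau|^2V-C\eta^{-1}|\mathcal E\psi|^2\big)-C\eta V-o(1).\tag{3.5}$$
Where $H<\sqrt\varepsilon$, we have $wF^2=o(1)$. We may then discard the non-negative term $(1-C\eta)w\Gamma^2$, so (3.5) holds there too.

**Step 3: integration.** Multiply (3.5) by $f$ and integrate by parts over $\Omega_{t_*+1}$. For small $\varepsilon$, $f$ vanishes near the outer boundary.

We have $\langle Y,\nabla u_\varepsilon\rangle=\varepsilon\langle Y,\partial_z\rangle$ and $|f'|^2\le C_ff$. Therefore
$$w|\langle Y,\nabla f\rangle|\le\tfrac\eta4fw|\tau|^2V+o(1),$$
and this term is absorbed.

The boundary term is $f(0)\int_\Sigma(c\varphi V-w\langle Y,n\rangle)$, where $c=\langle\nu,n\rangle$. Since $u_\varepsilon=0$ on $\Sigma$, there we have $H=\langle\nabla_n\nu,n\rangle+cH_\Sigma$, and so
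$$\langle\tau,n\rangle=c(H-cH_\Sigma).$$
Moreover $w|n^\top|=\varepsilon H^{\eta-1}\le\varepsilon^\eta$, so $w\langle Y-V\tau,n\rangle=o(1)$. The boundary integrand is therefore
$$\big(c(\varphi-wH)+wc^2H_\Sigma\big)V+o(1)\le(H_\Sigma+C\eta)V+o(1).$$

The remaining bulk term on the left is $\langle\nabla(fV),\varphi\nu\rangle$. By (3.2), it is at most
$$f'\varphi V\,|\nabla u_\varepsilon|^2/H+f\langle\nabla V,\nabla u_\varepsilon\rangle+C\eta f|\nabla V|.$$
Let $\varepsilon\to0$. On $\{\nabla u\ne0\}$, both $\nu$ and $H$ converge a.e. On $\{\nabla u=0\}$, $w\to0$ a.e. Dominated convergence gives the lemma. ∎

### 3.2 An inequality of Heintze–Karcher type

Put $\delta=\sqrt\eta$, $\varrho=bH/2$ and $\theta=\varrho/(\varrho+\delta)\in[0,1]$.

**Lemma 3.3.** *Suppose that the gap holds at some $\lambda'$ with $|\lambda-\lambda'|\le\delta$. Then, for smooth $\psi$ and $t<t_*$,*
$$\int_{\Omega_t}\frac{3b(a^2-k^2)}{4a}\,\big(2a\theta V-bHW\big)\ge-C\int_{\Omega_t}\big(\eta^{1/4}V+\mathrm{Err}\big).$$

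*Proof.* Apply Lemma 2.1 at $\lambda'$. Passing from $\lambda'$ to $\lambda$ changes $(D+a\omega)^{-1}$ by $O(\delta)$ in norm, because $a\ge k$. Hence, on a.e. leaf,
$$\|\sqrt{\varrho+\delta}\,(D+a\omega)^{-1}\sqrt{\varrho+\delta}\,\|\le1+C\sqrt\delta.$$
Testing on $(D+a\omega)\omega\psi/\sqrt{\varrho+\delta}$ gives
$$\int\frac{|(D+a\omega)\omega\psi|^2}{\varrho+\delta}\ge(1-C\sqrt\delta)\int\varrho V.$$
By the coarea formula, for any bounded $c=c(u)\ge0$,
$$\int_{\Omega_t}c\,\Big(\theta\,|(D+a\omega)\omega\psi|^2-(1-C\sqrt\delta)\varrho^2V\Big)\ge0.$$
Now $(D+a\omega)\omega\psi=2a\psi-\varrho\omega\psi-\omega\mathcal E\psi$ and $|\theta\varrho-\varrho|\le\delta$. Thus
$$\theta\,|(D+a\omega)\omega\psi|^2\le\varrho^2V+2a(2a\theta V-bHW)+C\delta V+C\,\mathrm{Err}.$$
Choosing $c=3b(a^2-k^2)/8a^2$ concludes the proof. ∎

### 3.3 The a priori estimate

By Lemma 2.1 and the hypothesis of Proposition 3.1, $\mathcal E$ is invertible on $\Sigma$ for every $\lambda\in[0,1]$. Its eigenvalues are therefore bounded away from zero, uniformly in $\lambda$.

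Let $X_\lambda\subset H^1(\Omega_t;\mathcal S)$ consist of the spinors whose trace on $\Sigma$ lies in the positive spectral subspace of $\mathcal E$. For $\Lambda\ge1$, define
$$L=\nabla^k_\nu-\Lambda\mathcal E:\ H^1\to L^2.$$

**Lemma 3.4.** *There are $\eta,\Lambda,c_0>0$ with the following property. Suppose that $\lambda=0$, or that the gap holds at some $\lambda'$ with $|\lambda-\lambda'|\le\delta$. Then, for a.e. $t<t_*$ and all $\psi\in X_\lambda$,*
$$\int_{\Sigma_t}\langle\psi,\mathcal E\psi\rangle+\int_{\Omega_t}|L\psi|^2\ge c_0\|\psi\|^2_{H^1(\Omega_t)}.\tag{3.6}$$

*Proof.* First let $\psi$ be smooth. Apply Lemma 3.2 with $f=\beta\zeta$, where $\zeta$ is a cut-off tending to the characteristic function of $[0,t]$ on $[0,\infty)$. Using (3.2), and in particular $\varphi\ge H$ on $\Sigma_t$, we obtain for a.e. $t$
$$-\beta(t)\int_{\Sigma_t}HV+\beta(0)\int_\Sigma(H_\Sigma+C\eta)V\ge\int_{\Omega_t}\big(\beta w\mathcal R-\dot\beta H^2V-\beta H\nu(V)-C\,\mathrm{Err}\big).$$
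The exceptional set of times is independent of $\lambda$. By separability it can be taken independent of $\psi$.

On the other hand, (2.1) and $B^a\psi=\mathcal E\psi+\beta H\psi$ give
$$\begin{aligned}\operatorname{div}\mathcal W^a(\psi)\ge{}&\tfrac\eta2|\nabla^\top\psi|^2+2\langle\nabla^k_\nu\psi,\mathcal E\psi\rangle+\beta H\nu(V)-\tfrac12\beta^2H^2V\\&+(\dot a-a\beta)HW+\tfrac14(\mathrm{Sc}+6a^2)V-C\,\mathrm{Err}.\end{aligned}$$
Integrate this and add the two inequalities. By (3.2), we may replace $w$ by $1$ in every term containing a factor $H$. By (3.1), the coefficients of $H^2V$ and $HW$ are then, respectively,
$$-\frac{\dot b}2-\frac{b(b^2-1)}8=0,\qquad\dot a-\frac{a(b^2-1)}2=-\frac{3b^2(a^2-k^2)}{4a}.$$
The coefficient of $V$ is $(\frac14+\frac12\beta w)(\mathrm{Sc}+6a^2)$. Since $w\ge\theta w\ge\theta-C\eta/\delta$, it is at least
$$\tfrac14(\mathrm{Sc}+6k^2)+\tfrac32b(a^2-k^2)\theta-C\sqrt\eta.$$
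We can now apply Lemma 3.3. It is not needed when $\lambda=0$, since then $a=k$. The result is
$$\begin{aligned}&\int_{\Sigma_t}\langle\psi,\mathcal E\psi\rangle-\int_\Sigma\big(\langle\psi,\mathcal E\psi\rangle-C\eta V\big)\\&\qquad\ge\int_{\Omega_t}\Big(\tfrac\eta2|\nabla^\top\psi|^2+2\langle\nabla^k_\nu\psi,\mathcal E\psi\rangle+\big(\tfrac14(\mathrm{Sc}+6k^2)-C\eta^{1/4}\big)V-C\,\mathrm{Err}\Big).\end{aligned}$$
By density this holds for all $\psi\in H^1$. If $\psi\in X_\lambda$ and $\eta$ is small, the integral over $\Sigma$ is non-negative.

Finally,
$$2\langle\nabla^k_\nu\psi,\mathcal E\psi\rangle=\Lambda^{-1}|\nabla^k_\nu\psi|^2+\Lambda|\mathcal E\psi|^2-\Lambda^{-1}|L\psi|^2.$$
Choose $\Lambda=(C+2)/\eta$, which absorbs the term $C\eta^{-1}|\mathcal E\psi|^2$. We also have $C\eta|\psi||\nabla\psi|\le\frac1{4\Lambda}|\nabla\psi|^2+C'\eta V$. Since $\mathrm{Sc}+6k^2$ has a positive minimum on $\overline{\Omega}_{t_*}$, (3.6) follows for small $\eta$. ∎

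### 3.4 Proofs of Proposition 3.1 and Theorem 1.4

*Proof of Proposition 3.1.* Let $X^0_\lambda=\{\psi\in X_\lambda:\psi_+=0\text{ on }\Sigma_t\}$. This is a continuous family of closed subspaces, since the spectral projections on $\Sigma$ depend continuously on $\lambda$. On $X^0_\lambda$,
$$\int_{\Sigma_t}\langle\psi,\mathcal E\psi\rangle=-\int_{\Sigma_t}(\varrho+a)V\le0.$$
So, whenever (3.6) holds, $L:X^0_\lambda\to L^2$ is bounded below.

**Step 1: solvability implies the gap.** Assume that (3.6) holds and that $L:X_\lambda^0\to L^2$ is onto. Given $\chi\in H^1(\Sigma_t;\mathcal S_+)$, there is then $\psi\in X_\lambda$ with $L\psi=0$ and $\psi_+=\chi$ on $\Sigma_t$. By (3.6) and (2.3),
$$0\le\int_{\Sigma_t}\langle\psi,\mathcal E\psi\rangle\le\int_{\Sigma_t}\Big(\frac{|D\chi|^2}{\varrho+a}-(\varrho-a)|\chi|^2\Big).$$
This is $G(p_\lambda(t),\mu_\lambda(t))$.

**Step 2: the case $\lambda=0$.** Here $\mathcal E=B^k$. For every $\Lambda\ge1$, (2.1) becomes
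$$\operatorname{div}\mathcal W^k(\psi)+\Lambda^{-1}|L\psi|^2=|\nabla^{k,\top}\psi|^2+\Lambda^{-1}|\nabla^k_\nu\psi|^2+(\Lambda-1)|B^k\psi|^2+\tfrac14(\mathrm{Sc}+6k^2)V.$$
Thus $L$ is bounded below on $X^0_0$, locally uniformly in $\Lambda$. For $\Lambda=1$ we have $L=\omega\mathcal D^k$, which has index zero by Lemmas 2.1 and 6.1. By the continuity method, $L$ is an isomorphism for all $\Lambda\ge1$. By Step 1, the gap holds at $0$.

**Step 3: continuation.** Fix $\eta$ and $\Lambda$ as in Lemma 3.4. Suppose that the gap holds at $\lambda'$, and that $L$ is an isomorphism at $\lambda'$ for a.e. $t$. Then (3.6) holds uniformly for $\lambda\in[\lambda',\lambda'+\delta]\cap[0,1]$. By the continuity method, $L$ is an isomorphism for these $\lambda$, and Step 1 gives the gap there.

We reach $\lambda=1$ in finitely many steps. Since $t_*$ is arbitrary, the proposition follows. ∎

*Proof of Theorem 1.4.* Fix $\mu_0\in(\mu(\Sigma),1)$. We claim that, for $k>\kappa$ close to $\kappa$,
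$$\int_\Sigma\Big(\frac H2-\kappa\Big)|\chi|^2\le\mu_0\int_\Sigma\frac{|D\chi|^2}{H/2+k}.$$
For $\kappa=1$ this is clear. For $\kappa=0$ we argue on each component. The claim is trivial if $H\equiv0$. Otherwise, $\mu(\Sigma)<\infty$ and unique continuation show that $D$ is invertible. The best constant is then $\|\sqrt{H/2}\,D^{-1}\sqrt{H/2+k}\,\|^2$, which is continuous at $k=0$.

It follows that $\Sigma$ satisfies $G(k,\mu_0)$ strictly. Also $\mathrm{Sc}>-6k^2$, so Proposition 3.1 applies with $p_0=k$. The flow does not depend on $k$. Letting $k\downarrow\kappa$, monotone convergence shows that
$$\Sigma_t\text{ satisfies }G\big(\kappa,\,1-(1-\mu_0)e^{-t/2}\big)\quad\text{for a.e. }t.\tag{3.7}$$
Let $\mu_0\downarrow\mu(\Sigma)$ and recall that $|\Sigma_t|=e^tA$. ∎

## 4. Comparison with the total mass

Write $A=4\pi r_0^2$ and $r=r_0e^{t/2}$, so that $|\Sigma_t|=4\pi r^2$. Put $h=H/2+\kappa$ and $h'=H/2-\kappa$.

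### 4.1 Asymptotics of the leaves

We use two model spinors. In $\mathbb R^3$ they are orthogonal constant spinors $\epsilon_1,\epsilon_2$ with $|\epsilon_i|^2=1/2$. In $\mathbb H^3$ they are the Killing spinors
$$\big(\cosh\tfrac s2+\sinh\tfrac s2\,\sigma(\partial_s)\big)\epsilon_i,$$
where the $\epsilon_i$ are now radially parallel.

Transplant these to the end of $M$ by the symmetric isometry between the two metrics, and extend them to smooth spinors $\psi_1,\psi_2$. Witten's asymptotic computation [Wi, Ba1, CH] shows that $\nabla^\kappa\psi_i\in L^2$, and that the flux of $\sum_i\mathcal W^\kappa(\psi_i)$ at infinity is $4\pi\mathsf E$. Here $\mathsf E=m$ if $\kappa=0$. By (2.1) this vector field has integrable divergence, so
$$\sum_i\int_{\Sigma_t}\langle\psi_i,B^\kappa\psi_i\rangle\to4\pi\mathsf E\qquad\text{as }t\to\infty.\tag{4.1}$$
Define
$$I(t)=\sum_i\int_{\Sigma_t}h\,|(\psi_i)_-|^2,\qquad J(t)=\sum_i\int_{\Sigma_t}|(\psi_i)_+|^2.$$

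**Lemma 4.1.** *Along any sequence of regular leaves with $t\to\infty$ and $I=O(r)$, we have $\liminf I/r\ge2\pi$. If $\kappa=1$, also $\liminf J/r^3\ge4\pi$.*

*Proof.* **Step 1: the flat case.** Here $I=\frac14\int H$. By the blow-down lemma [HI, Lemma 7.1], $|x|/r\to1$ uniformly on $\Sigma_t$. The first variation formula for the field $x/|x|$ gives $\int H\ge(8\pi-o(1))r$.

**Step 2: the hyperbolic case, first estimates.** Let $\alpha=\min(q,2)>1$. The coordinate spheres have mean curvature $2+O(e^{-\alpha s})$. Hence $2s+e^{-s}$ is a subsolution and $2s-e^{-s}$ is a supersolution near infinity. The comparison principle [HI, Theorem 2.2] gives $|u-2s|\le C$. Thus
$$\rho:=r^{-1}\sinh s\in[C^{-1},C]\quad\text{on }\Sigma_t.$$

Let $\vartheta$ be the angle between $\nu$ and the transplanted field $\partial_s$. Then $\sum_i|\psi_i|^2=\cosh s$ and $\sum_i\langle\omega\psi_i,\psi_i\rangle=\sinh s\cos\vartheta$. Therefore
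$$I=\frac14\int_{\Sigma_t}(H+2)\big(e^{-s}+\sinh s\,(1-\cos\vartheta)\big).$$
The assumption $I=O(r)$ gives $\int(1-\cos\vartheta)=O(1)$.

The tangential divergence of $e^{-s}\partial_s$ is $e^{-s}(2\cos^2\vartheta+o(1))$. By the first variation formula,
$$\int He^{-s}\ge2\int e^{-s}-o(r).$$
Introduce the measure $d\varsigma=(r\rho)^{-2}dA$ on $\Sigma_t$ and the function $Q=r\rho\sin\vartheta$. Using $H\ge0$ in the angular term, we find
$$\frac Ir\ge\frac12\int\rho\,d\varsigma+\frac14\int\rho\,Q^2d\varsigma-o(1).\tag{4.2}$$
Moreover,
$$\frac J{r^3}=\int\rho^3d\varsigma+o(1),\qquad\int\rho^2d\varsigma=4\pi.\tag{4.3}$$
Measuring angles and areas with $g_{\mathbb H}$ instead of $g$ changes $Q$ by $O(r^{1-q})$, and $\varsigma$ by a factor $1+o(1)$. We do so from now on.

**Step 3: passage to $\mathbb S^2$.** The radial projection $\Sigma_t\to\mathbb S^2$ has degree one, and its Jacobian with respect to $\varsigma$ is $\cos\vartheta$. Since $\int(1-\cos\vartheta)\,d\varsigma\to0$, two things follow:

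- outside a set of directions whose measure tends to zero, each ray meets $\Sigma_t$ exactly once;
- the projection of $\varsigma$ tends to the round measure in total variation.

Define $v_t$ on $\mathbb S^2$ by integrating $d\sqrt\rho$ over the part of each ray enclosed by $\Sigma_t$ in $\mathbb H^3$. The functions $v_t$ are uniformly bounded, and they equal $\sqrt\rho$ on rays with a single intersection. The divergence theorem gives, for smooth vector fields $Z$ on $\mathbb S^2$,
$$\Big|\int_{\mathbb S^2}v_t\operatorname{div}Z\Big|\le\frac{1+o(1)}2\int\sqrt\rho\,Q\,|Z|\,d\varsigma.$$
So $v_t$ is bounded in $BV$. Any subsequence has a further subsequence converging in $L^1$ to some $v$, and then $\int\rho^\ell d\varsigma\to\int v^{2\ell}$ for $\ell=1,2,3$. By Cauchy–Schwarz in the last display, $v\in H^1$ and
$$\int|\nabla v|^2\le\liminf\frac14\int\rho\,Q^2d\varsigma.$$

By (4.3), $\int v^4=4\pi$. Beckner's inequality [Be] on $\mathbb S^2$ states that
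$$\int(v^2+|\nabla v|^2)\ge\Big(4\pi\int v^4\Big)^{1/2}.$$
Together with (4.2), this gives $\liminf I/r\ge2\pi$. Hölder's inequality gives $\int v^6\ge4\pi$, which is the claim about $J$. ∎

### 4.2 Proofs of Theorems 1.3 and 1.6

**Proposition 4.2.** *Let $x\in(0,1)$ and $y\in[0,1)$, with $y=0$ if $\kappa=0$. Suppose that a.e. leaf $\Sigma_t$ satisfies $G(p,\mu)$, where*
$$\mu=1-xe^{-t/2},\qquad p^2=\kappa^2-ye^{-3t/2}.$$
*Then $2m(M,g)\ge xr_0+yr_0^3$.*

*Proof.* Put $d=\kappa-p$. Let $\mu'=\mu$ if $\kappa=0$, and $\mu'=\mu/p$ if $\kappa=1$. Then
$$1-\mu'=\frac{xr_0+o(1)}r,\qquad d=\frac{yr_0^3+o(1)}{2r^3}.$$
The hypothesis implies $\int(h'+d)|\chi|^2\le\mu'\int|D\chi|^2/h$. Take $\chi=\chi_i:=(\psi_i)_+$ and apply (2.3) with $T=B^\kappa$. This gives
$$(1-\mu')\int\frac{|D\chi_i|^2}h+d\int|\chi_i|^2\le\int\langle\psi_i,B^\kappa\psi_i\rangle+\int\frac{|B^\kappa\psi_i|^2}h.\tag{4.4}$$
Since $H\le2h$, the coarea formula yields
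$$\int_0^\infty\!\!\int_{\Sigma_t}\frac{|B^\kappa\psi_i|^2}h\,dt\le4\int_M|\nabla^\kappa\psi_i|^2<\infty.$$
So the last term of (4.4) tends to zero along a sequence of times.

We have $D\chi_i=h(\psi_i)_-+(B^\kappa\psi_i)_-$. Summing (4.4) over $i$ and using (4.1), we obtain along that sequence
$$(1-\mu')\big(\sqrt I-o(1)\big)_+^2+dJ\le4\pi\mathsf E+o(1).$$
In particular $I=O(r)$. Lemma 4.1 then gives $2\pi xr_0+2\pi yr_0^3\le4\pi\mathsf E$, and the chart was arbitrary. ∎

*Proof of Theorem 1.3.* Combine (3.7) with Proposition 4.2, taking $x=1-\mu_0$ and $y=0$. Then let $\mu_0\downarrow\mu(\Sigma)$. ∎

*Proof of Theorem 1.6.* Since $\Sigma$ is outer-minimising, $H\ge0$ and $A=|\Sigma|$. For $H_0\ge2$, the claim follows from Theorem 1.3 and Proposition 1.2(3), which is proved below.

For $H_0<2$, choose $p_0\in(H_0/2,1)$ and $\mu_0\in(0,p_0^2)$. If $p\ge p_0$, then $H/2-p<0$, so $G(p,\mu_0)$ holds strictly. Apply Proposition 3.1 with $k>1$ close to $1$, and let $k\downarrow1$. Proposition 4.2 gives
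$$2m\ge(1-\mu_0)r_0+(1-p_0^2)r_0^3.$$
Let $\mu_0\downarrow0$, and then $p_0\downarrow H_0/2$. ∎

## 5. Lower bounds on the Bartnik mass

### 5.1 Proof of Proposition 1.2

(1) If $h\equiv0$, then $\mu(\Sigma)=0$ and $m_D(\Sigma)>0$. Otherwise, consider $\mathcal D^\kappa$ on $\Omega$ with the boundary condition $\psi_+=0$. By (2.1), an element of its kernel is $\nabla^\kappa$-parallel and vanishes where $h>0$, so it is zero.

By Lemma 6.1, we can therefore solve $\mathcal D^\kappa\psi=0$ with prescribed $\psi_+=\chi$. Then (2.1) and (2.3) give
$$\int_\Omega|\nabla^\kappa\psi|^2\le\int_\Sigma\Big(\frac{|D\chi|^2}h-h'|\chi|^2\Big).$$
Hence $\mu(\Sigma)\le1$.

If $\mu(\Sigma)=1$, the right-hand side vanishes for some $\chi\ne0$. For $\kappa=1$ this follows from Rellich's theorem. For $\kappa=0$ it follows from the compactness of $\sqrt h\,D^{-1}\sqrt h$ on the non-minimal components. So $\Omega$ carries a non-zero $\nabla^\kappa$-parallel spinor. This forces $\mathrm{Ric}=-2\kappa^2g$, and hence constant curvature.

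For a domain in the model space, choose a boundary point where $h>0$, and a $\nabla^\kappa$-parallel spinor with $\psi_-\ne0$ there. Then (2.3) gives
$$\int h'|\psi_+|^2=\int\frac{|D\psi_+|^2}h=\int h|\psi_-|^2>0,$$
so $\mu(\Sigma)=1$.

(2), (3) By [Bä], the Dirac eigenvalues of any metric on $\mathbb S^2$ have squares at least $4\pi/\text{area}$. Applied to the metric $f^2g|_\Sigma$, where $f>0$, this reads
$$\int f|\chi|^2\le\frac1{4\pi}\int f^2\cdot\int\frac{|D\chi|^2}f.$$
For (2), take $f=H/2+\varepsilon$ and let $\varepsilon\downarrow0$. For (3), take $f=1$, and use $h'\le H_0/2-1$ and $h\le H_0/2+1$. ∎

### 5.2 Proof of Theorem 1.5

In view of Proposition 1.2, only the first inequality remains. Let $\tilde M$ be an admissible extension, with any spin structure. If $m_D(\partial\Omega)=0$, the claim is the positive mass theorem [Wi, He, CH].

Otherwise, apply Theorem 1.3 to $\tilde M\setminus\operatorname{int}\Omega$, whose boundary is $\partial\Omega\sqcup\partial\tilde M$. The value of $\mu$ on a disjoint union is the maximum of its values on the components, and $\mu$ vanishes on minimal components. The outer-minimising condition gives $A\ge|\partial\Omega|$. Hence $m(\tilde M)\ge m_D(\partial\Omega)$. ∎

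### 5.3 Proof of Theorem 1.7

Put $\mathsf m=\frac34\operatorname{tr}_{\mathbb S^2}\mathsf h$, so that
$$(\mathsf E,\mathsf P)=\frac1{4\pi}\int_{\mathbb S^2}\mathsf m\,(1,x).$$
The coordinate sphere $S_r$ has induced metric $r^2(g_{\mathbb S^2}+O(r^{-3}))$ and mean curvature
$$H=2\sqrt{1+r^{-2}}-2\mathsf m\,r^{-3}+O(r^{-4}).$$
Thus $h$ is constant up to $O(r^{-3})$, and $r^2hh'=1-2\mathsf m/r+O(r^{-2})$. It follows that
$$\mu(S_r)=\sup_\chi\frac{\int_{\mathbb S^2}(1-2\mathsf m/r)|\chi|^2}{\int_{\mathbb S^2}|D\chi|^2}+O(r^{-2}).$$

On the unit sphere, the lowest eigenvalue of $D^2$ on $\mathcal S_+$ is $1$. Its eigenspinors are the positive parts of constant spinors of $\mathbb R^3$, so $|\chi|^2$ is proportional to $1+\langle x,e\rangle$ for a unit vector $e$. First order perturbation theory gives
$$\mu(S_r)=1-\frac2r\big(\mathsf E-|\mathsf P|\big)+O(r^{-2}).$$
Since $\mathsf P=0$, and $\mathsf E\ge0$ by the positive mass theorem, we conclude that $m_D(S_r)\to m(M,g)$.

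The end is foliated by mean convex coordinate spheres, so $S_r=\partial B_r$ is outer-minimising for large $r$. Fix such an $r$, take $i$ with $B_r\Subset\Omega_i$, and let $\tilde M$ be an admissible extension of $\Omega_i$. For every bounded $\Omega'\supset B_r$ in $\tilde M$, submodularity of the perimeter $\mathrm P$ gives
$$|S_r|\le\mathrm P(\Omega'\cap\Omega_i)\le\mathrm P(\Omega')+\mathrm P(\Omega_i)-\mathrm P(\Omega'\cup\Omega_i)\le\mathrm P(\Omega').$$
So $\tilde M$ is also admissible for $B_r$. As $M$ itself is admissible for $\Omega_i$, Theorem 1.5 yields
$$m_D(S_r)\le m_B(B_r)\le m_B(\Omega_i)\le m(M,g).$$
Let $i\to\infty$, and then $r\to\infty$. ∎

## 6. Appendix: an index computation

Let $\Omega$ be compact with boundary $\Sigma\sqcup\Sigma'$. Here $\Sigma$ is smooth, possibly empty, with inward normal, and $\Sigma'$ is regular, with outward normal. Assume that $T_c=D+k\omega-cH/2$ is invertible on $\Sigma$ for all $c\in[0,1]$.

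Let $Z_c\subset H^1(\Omega;\mathcal S)$ be defined by two conditions: the trace on $\Sigma$ lies in the positive spectral subspace of $T_c$, and $\psi_+=0$ on $\Sigma'$.

**Lemma 6.1.** *If $\Sigma'$ is smooth, or if $\mathcal D^k:Z_1\to L^2$ is bounded below, then this operator is Fredholm of index zero.*

*Proof.* Suppose first that $\Sigma'$ is smooth. Both boundary conditions are elliptic [BB]. The index is unaffected by bounded terms of order zero, and by continuous deformations of the boundary condition. So it suffices to consider $\mathcal D$ on $Z_0$.

By Green's formula, the adjoint boundary conditions are that $\omega\psi$ lie in the negative spectral subspace of $T_0$ on $\Sigma$, and that $\psi_-=0$ on $\Sigma'$. Now $j$ anticommutes with $\mathcal D$ and with $\omega$, and $j\omega$ anticommutes with $T_0$. Hence $j$ maps the kernel bijectively onto the kernel of the adjoint, and the index is zero.

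If $\Sigma'$ is only regular, approximate it in $W^{2,4}$ by smooth surfaces. Identify the domains by diffeomorphisms tending to the identity in $W^{2,4}$. Identify the bundles by unitary maps which intertwine the boundary operators $\omega$ and tend to the identity in $W^{1,4}$. Both identifications can be taken trivial near $\Sigma$.

By Sobolev embedding, the transported operators converge in norm as maps $Z_1\to L^2$. The limit is semi-Fredholm by assumption, so it has the same index. ∎
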